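\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}

\newcommand{\setC}{\ensuremath{\mathbb{C}}}
\newcommand{\cO}{\ensuremath{\mathcal{O}}}
\newcommand{\dD}{\mathrm{d}}
\newcommand{\bpa}{\bar\partial}
\newcommand{\dast}{\mathbin{\tilde\ast}}

\begin{document}

\title{Star Products with Separation of Variables for analytic
K\"ahler--Poisson Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that every real analytic Poisson structure of type $(1,1)$ on a
complex manifold, however degenerate, has a canonical deformation
quantization with separation of variables. The result extends to smooth
structures whose degeneracy is of analytic type.
\end{abstract}

\vspace{1cm}

Every Poisson manifold carries a star product \cite{Kon}. On a complex
manifold with a Poisson structure of type $(1,1)$, called a
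K\"ahler--Poisson manifold, one asks for more, namely for an analogue of
normal ordering. Such star products with separation of variables were
constructed for nondegenerate structures by Karabegov \cite{Kar96} and
by Bordemann and Waldmann \cite{BW}. Their formulas contain the inverse
of the Poisson tensor. For degenerate structures the underlying formal
symplectic groupoid always exists \cite{Kar05}, but the star product is
known only in special situations. These include constant rank, where one
quantizes each leaf, and structures which vanish on a Levi nondegenerate
hypersurface \cite{LTW,Kar08}, see also \cite{Eng}. The existence problem
left by these works has to our knowledge remained open, even for
polynomial tensors on $\setC^d$. In this letter we solve it for all real
analytic structures and for a class of smooth ones which contains the
hypersurface case.

We use an idea from Nowak's quantization of integrable Poisson structures
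on $\mathbb{R}^3$ \cite{Now}. He observed that the Hochschild
differential is inverted by forming constant linear combinations of
coefficients. The recursion for a star product therefore stays inside a
suitable class of operators, and only the 1-differential terms need a
separate argument. His class of ordered polynomial operators is too small
for general Poisson structures \cite{Dito,Wil}. We apply the same
mechanism to the operators which have no pole along a given hypersurface,
and we control their 1-differential terms by a special choice of the
Karabegov form.

In holomorphic coordinates a K\"ahler--Poisson structure is given by a
Hermitian matrix $g^{lk}$, of arbitrary rank and signature, such that
\begin{displaymath}
  \{u,v\}~=~i\,g^{lk}\Big(
  \frac{\partial u}{\partial\bar z^l}\frac{\partial v}{\partial z^k}-
  \frac{\partial v}{\partial\bar z^l}\frac{\partial u}{\partial z^k}\Big)
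\end{displaymath}
satisfies the Jacobi identity. A {\em star product with separation of
variables} for $g$ is an associative product
\begin{displaymath}
  u\ast v~=~uv+\sum_{n=1}^\infty\hbar^nM_n(u,v)~,\qquad
  M_1(u,v)=g^{lk}\frac{\partial u}{\partial\bar z^l}
  \frac{\partial v}{\partial z^k}~,
\end{displaymath}
where the bidifferential operators $M_n$ vanish on constants and
differentiate $u$ only with respect to $\bar z$ and $v$ only with respect
to $z$. In particular $a\ast v=av$ for holomorphic $a$ and $u\ast b=ub$
for antiholomorphic $b$.

Our main result is:
\begin{theorem}\label{main}
  Let $g$ be a real analytic K\"ahler--Poisson structure on a complex
  manifold. Then $g$ has a star product with separation of variables
  whose coefficients are real analytic. It can be chosen compatibly with
  restriction to open sets and with all biholomorphic maps preserving
  $g$.
\end{theorem}

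{\bf Proof:}
We will single out one star product on every pseudo-K\"ahler manifold,
apply it on the symplectic leaves of maximal dimension, and show that its
coefficients have no poles where the rank of $g$ drops.

Let $g$ first be invertible, with inverse matrix $\omega$. We write
$x^1,\ldots,x^r$ for holomorphic and $y^1,\ldots,y^r$ for antiholomorphic
coordinates, $\partial_k$ and $\bpa_l$ for the derivatives, and
$\partial\bpa\Phi$ for the closed $(1,1)$-form with matrix
$\partial_k\bpa_l\Phi$. We need the following known facts. They are of
algebraic nature, and hold equally for holomorphic functions of
independent variables $x$ and $y$ depending on parameters.
\begin{itemize}
  \item The star products with separation of variables for $g$ correspond
  bijectively to the series
  $\Omega=\omega+\hbar\Omega_1+\hbar^2\Omega_2+\ldots$ of closed
  $(1,1)$-forms. If locally $\Omega=\partial\bpa\Phi$, then
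  \begin{equation}\label{LR}
    \partial_k\Phi\ast v=(\partial_k\Phi+\hbar\partial_k)v~,\qquad
    u\ast\bpa_l\Phi=(\bpa_l\Phi+\hbar\bpa_l)u~.
  \end{equation}
  A formal series of differential operators is a left multiplication
  $v\mapsto u\ast v$ if and only if it commutes with all $y^l$ and all
  $\bpa_l\Phi+\hbar\bpa_l$ \cite{Kar96}.

  \item Write, with multiindices $\alpha$ and $\beta$,
  \begin{equation}\label{coeff}
    M_n(u,v)=\sum_{\alpha,\beta\neq0}M_n^{\beta\alpha}\,
    \bpa^\beta u\,\partial^\alpha v~.
  \end{equation}
  The $M_n^{\beta\alpha}$ are universal polynomials in $g$ and in
  $\Omega_0=\omega,\Omega_1,\ldots,\Omega_{n-1}$ and their derivatives.
  An explicit formula, a sum over graphs without oriented cycles, is
  given in \cite{Gam}.

  \item The Berezin transform
  $I=1+\sum\hbar^nM_n^{\beta\alpha}\bpa^\beta\partial^\alpha$ is
  characterized by $I(ab)=b\ast a$ for $a=a(x)$, $b=b(y)$. The dual
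  product
  \begin{displaymath}
    u\dast v~:=~I^{-1}(Iv\ast Iu)
  \end{displaymath}
  is a star product with separation of variables for $-g$ \cite{Kar98}.
\end{itemize}
Let $\tilde\Omega=\partial\bpa\tilde\Phi=-\omega+\ldots$ be the form of
the dual product. We obtain globally defined closed $(1,1)$-forms $\Xi_n$
from
\begin{equation}\label{defXi}
  \Xi~=~\sum_{n=0}^\infty\hbar^n\Xi_n~:=~\frac1\hbar(\Omega+\tilde\Omega)~.
\end{equation}
By (\ref{LR}) both $\partial_k\tilde\Phi$ and $-I^{-1}\partial_k\Phi$
have the $\dast$-commutator $\hbar\delta_k^j$ with $x^j$. A series which
commutes with all $x^j$ depends only on $x$, as one sees order by order
from the invertibility of $g$. Therefore
\begin{equation}\label{Xiformula}
  \hbar\,\Xi_{kl}~=~\bpa_l\,(1-I^{-1})\,\partial_k\Phi~.
\end{equation}
Every term of $1-I^{-1}$ contains a factor $\hbar$ and a derivative
$\bpa$. Hence $\Xi_n$ is a universal polynomial in $g$ and in
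$\Omega_0,\ldots,\Omega_n$ and their derivatives. It does not involve
$\Omega_{n+1}$, so the following recursion makes sense.
\begin{definition}
  The normalized star product of a nondegenerate $g$ is the star product
  with separation of variables whose form satisfies
  \begin{equation}\label{norm}
    \Omega_{n+1}~=~\zeta(-n)\,\Xi_n\qquad\mbox{for all }n\geq0~.
  \end{equation}
  Here $\zeta(0)=-\frac12$, and $\zeta(-n)=-B_{n+1}/(n+1)$ for $n\geq1$,
  with the Bernoulli numbers $B_n$.
\end{definition}
Examples:
\begin{itemize}
  \item One always has $\Omega_1=-\frac12\partial\bpa\log\det\omega$. For
  constant $g$ all corrections vanish and we get the usual normal ordered
  product.

  \item For $r=1$ and $g=x+y$ the standard choice $\Omega=\omega$ leads
  to $M_3(y,x)=-\frac1{12}(x+y)^{-1}$, which does not extend to the zeros
  of $g$. The normalized product has $y\ast x=(x+\hbar)(y+\hbar)$.
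\end{itemize}
We will see that the second example shows the only kind of pole which has
to be removed.

The normalized product does not depend on the coordinates, and its
coefficients are universal polynomials in $g$ and the derivatives of
$\omega$. We need this in terms of moving frames. By a {\em frame for}
$g$ we mean linearly independent vector fields $E_1,\ldots,E_r$ of type
$(1,0)$ and $E'_1,\ldots,E'_r$ of type $(0,1)$ with
\begin{equation}\label{frame}
  g^{lk}\,\bpa_l\otimes\partial_k~=~\sum_{i=1}^rE'_i\otimes E_i~.
\end{equation}
The $E_i'$ need not be conjugate to the $E_i$. Let $E_a$ run through all
$2r$ fields. As a two-form, $\omega$ has the constant components
$\omega(E_i,E'_j)=\delta_{ij}$. The components of the brackets
$[E_a,E_b]$ are therefore, up to sign, the structure functions
\begin{displaymath}
  C_{abc}~:=~\omega([E_a,E_b],E_c)~.
\end{displaymath}
The normalized product has the following property:
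\begin{itemize}
  \item[(F)] $M_n(u,v)$ is a polynomial, depending only on $n$ and $r$,
  in the functions obtained by applying the $E_a$ repeatedly to $u$, $v$
  and the $C_{abc}$.
\end{itemize}
To see this at a given point, use Bochner's normal coordinates \cite{Boc}
whose coordinate vectors at this point are the $E_a$. To any prescribed
order, $\omega$ then has a potential $\sum x^iy^i$ plus terms of degree at
least two in both $x$ and $y$. Each of these Taylor coefficients equals a
component of a covariant derivative of the curvature, up to sign and up to
a polynomial in coefficients of lower order. By induction the Taylor
coefficients of $\omega$, $u$ and $v$ are universal polynomials in the
frame components of the covariant derivatives of the curvature, of $u$ and
of $v$. The metric is constant in the frame, so by Koszul's formula the
connection coefficients are constant linear combinations of the $C_{abc}$.
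This proves (F).

We now drop the assumption that $g$ is invertible. We may take the
manifold connected. Let $r$ be the maximal rank of $g$, which is attained
on an open dense set $U$. The symplectic leaves in $U$ are pseudo-K\"ahler
submanifolds of complex dimension $r$, and a frame for $g$, defined again
by (\ref{frame}), is tangent to them. By (F) the normalized products of
the leaves fit together to a star product with separation of variables on
$U$. It has the invariance stated in the theorem. If its coefficients
extend analytically to the whole manifold, all other assertions follow by
continuity.

Let $\Delta$ be an $r\times r$ minor of $g$ which does not vanish
identically, formed from the rows $l_1,\ldots,l_r$. Where $\Delta\neq0$
there is a unique frame with $E_i=g^{l_ik}\partial/\partial z^k$. By
Cramer's rule its components and structure functions are polynomials in
$\Delta^{-1}$, $g$ and the derivatives of $g$. So every coefficient of
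$M_n$ in the coordinates $z,\bar z$ has the form
\begin{equation}\label{quot}
  P/\Delta^N~,\qquad\mbox{$P$ a polynomial in $g$ and its derivatives.}
\end{equation}
Fix a point, regard $z$ and $\bar z$ as independent complex variables, and
let $A$ be the ring of convergent power series at this point. It is
factorial. Hence it suffices to prove, for every prime element $f\in A$,
that the quotients (\ref{quot}) lie in the discrete valuation ring
$\cO=A_{(f)}$ of fractions whose denominator is not divisible by $f$.

The Smith normal form of the matrix $g$ over $\cO$ gives
\begin{equation}\label{smith}
  g~=~\sum_{i=1}^rf^{k_i}\,e'_i\otimes e_i~,\qquad k_i\geq0~,
\end{equation}
where the $e_i$ and the $e'_i$ are part of bases of the $\cO$-modules of
vector fields of type $(1,0)$ and $(0,1)$. Let $e_a$ run through these
$2r$ fields, and put $k_a=k_i$ for $e_a=e_i$ or $e'_i$. Their span $F$
over $\cO$ consists of all vector fields with coefficients in $\cO$ which
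are tangent to the leaves. It is therefore closed under brackets. The
symplectic form of the leaves is given by $\omega(e_i,e'_j)=
f^{-k_i}\delta_{ij}$ and vanishes on two fields of the same type.

Let $m=\max k_i$. If $m=0$, the $e_a$ are a frame for $g$ and (F) gives
the claim. So let $m=k_j\geq1$, and let $e_a$ be different from $e_j$ and
$e'_j$. In the equation $\dD\omega(e_a,e_j,e'_j)=0$ the three terms with
brackets lie in $f^{-m}\cO$, and the only other term is
$e_a(f^{-m})=-mf^{-m-1}e_af$. We conclude
\begin{equation}\label{tangent}
  e_af\in f\cO\qquad\mbox{if $k_j=m$ and $e_a\neq e_j,e'_j$}~.
\end{equation}
If the maximum is attained twice, this applies to all $e_a$. After
renumbering we are left with three cases:
\begin{enumerate}
  \item $m\geq2$, or $e_af\in f\cO$ for all $a$.

  \item $k_1=1$, $k_i=0$ for $i\geq2$, and exactly one of $e_1f$ and
  $e'_1f$ is a unit of $\cO$.

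  \item $k_1=1$, $k_i=0$ for $i\geq2$, and both $e_1f$ and $e'_1f$ are
  units.
\end{enumerate}

In the first two cases we will find a frame for $g$ without poles in its
structure functions. Such frames span a symplectic Lie algebroid, which is
also the device used in \cite{LTW} for a Levi nondegenerate hypersurface.

In case 1 adjoin a square root $s$ of $f$, and put $\cO'=\cO[s]$ and
$E_a=s^{k_a}e_a$. This is a frame for $g$. We have
\begin{displaymath}
  \lambda_a~:=~\frac{E_as}{s}~=~\frac{s^{k_a}\,e_af}{2f}~\in~\cO'~,
\end{displaymath}
because by (\ref{tangent}) either $e_af\in f\cO$ or $k_a=m\geq2$. In
particular the $E_a$ map $\cO'$ to itself. From
\begin{displaymath}
  [E_a,E_b]~=~s^{k_a+k_b}[e_a,e_b]+k_b\lambda_aE_b-k_a\lambda_bE_a
\end{displaymath}
we get $C_{abc}\in s^{k_a+k_b-k_c}\cO'+\cO'$. Thus $C_{abc}\in\cO'$ if
$k_c\leq k_a+k_b$. If $k_c>k_a+k_b$, then $k_a\leq k_b+k_c$ and
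$k_b\leq k_c+k_a$, so $C_{bca}$ and $C_{cab}$ lie in $\cO'$. But
$\dD\omega=0$ reads
\begin{displaymath}
  C_{abc}+C_{bca}+C_{cab}~=~0~,
\end{displaymath}
and $C_{abc}\in\cO'$ follows again. By (F) the quotients (\ref{quot}) lie
in $\cO'$. They also lie in the field of fractions of $\cO$, hence in
$\cO$.

In case 2 let, say, $e_1f$ be the unit. Replacing $e_1$ by $fe_1$ turns
the $e_a$ into a frame for $g$. By (\ref{tangent}) this frame is a basis
of the module $\{X\in F:Xf\in f\cO\}$, which is closed under brackets. So
the structure functions lie in $\cO$, and (F) gives the claim.

It remains to treat case 3, and only here will (\ref{norm}) be used. Let
$o$ be a generic point of the hypersurface $D=\{f=0\}$, so that the $e_a$
are holomorphic and independent at $o$ and $e_1f$, $e'_1f$ do not vanish
there. We call a function {\em regular} if it is holomorphic near $o$, and
use the same word for operators and formal series with regular
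coefficients. We have to show that the $M_n$ are regular.

The distribution $F$ and its parts of type $(1,0)$ and $(0,1)$ are
involutive. By the theorem of Frobenius there are coordinates
$x^1,\ldots,x^r$, $y^1,\ldots,y^r$, $c$ near $o$ in which these two parts
are spanned by the $\partial_k$ and by the $\bpa_l$. The remaining
coordinates $c$ are parameters from now on. Outside $D$ we are in the
nondegenerate situation. By (\ref{tangent}) the covectors dual to $e_1$
and $e'_1$ are proportional along $D$ to $\partial f$ and $\bpa f$, so
\begin{displaymath}
  \omega_{kl}~=~h\,\frac{\partial_kf\;\bpa_lf}{f}+\mbox{regular}~,
  \qquad h(o)\neq0~.
\end{displaymath}
Since $\omega$ is closed, its residue
$h\,\bpa_lf\,\dD y^l=-h\,\partial_kf\,\dD x^k$ is a closed one-form on
$D$. The $x^k$ together with $r-1$ of the $y^l$ are coordinates on $D$.
Closedness therefore means that $h\,\partial_kf=\partial_ka$ on $D$ for a
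function $a(x,c)$. In the same way $h\,\bpa_lf=\bpa_lb$ on $D$ for a
function $b(y,c)$. Then $a+b$ is constant on $D$ for fixed $c$, and we may
assume that it vanishes there. It follows that $a+b=hf+O(f^2)$. We replace
$f$ by $a+b$ and take $a$ and $b$ as the coordinates $x^1$ and $y^1$. The
result is the normal form
\begin{equation}\label{normalform}
  f=x^1+y^1~,\qquad
  \omega=\partial\bpa\,(f\log f-f+\Psi_0)~,\qquad\Psi_0\mbox{ regular.}
\end{equation}
By (\ref{smith}) the function $f\det\omega$ does not vanish at $o$. Hence
the matrix $(\partial_k\bpa_l\Psi_0)_{k,l\geq2}$ is invertible at $o$.

Define functions $w_n$ and a formal series $G$ by
\begin{equation}\label{defG}
  \sum_{n=0}^\infty\hbar^nw_n=-\log(f+\hbar)~,\qquad
  G(f)=f\log f-f+\sum_{n=0}^\infty\hbar^{n+1}\zeta(-n)\,w_n~.
\end{equation}
Then $G(f)-(f+\frac\hbar2)\log\hbar+\frac\hbar2\log2\pi$ is Stirling's
series for $\hbar\log\Gamma(f/\hbar+1)$, and the functional equation of
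$\Gamma$ becomes
\begin{equation}\label{gamma}
  G(f+\hbar)-G(f)~=~\hbar\log(f+\hbar)~.
\end{equation}
Let $\Psi=\Psi_0+\hbar\Psi_1+\ldots$ be any regular series beginning with
$\Psi_0$. We will prove that the star product with the potential
$\Phi=G(f)+\Psi$ has the following two properties:
\begin{itemize}
  \item[(a)] All $M_n$ are regular.

  \item[(b)] The form $\Xi+\partial\bpa\log(f+\hbar)$ is regular.
\end{itemize}

Let $S=\exp(\hbar\partial_1)$ be the shift $x^1\mapsto x^1+\hbar$. An
operator $\sigma S^{\pm1}$, where $\sigma$ is a series of functions
invertible outside $D$, commutes with the $y^l$. It commutes with
$\bpa_l\Phi+\hbar\bpa_l$ exactly if
\begin{equation}\label{crit}
  \hbar\,\bpa_l\log\sigma~=~(S^{\pm1}-1)\,\bpa_l\Phi~.
\end{equation}
So (\ref{crit}) is the condition for $\sigma S^{\pm1}$ to be a left
multiplication, necessarily by $\sigma$. It holds with the upper sign for
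\begin{equation}\label{deftau}
  \tau~:=~\exp\Big(\frac{S\Phi-\Phi}{\hbar}\Big)
  ~=~(f+\hbar)\exp\Big(\frac{S\Psi-\Psi}{\hbar}\Big)~,
\end{equation}
where we have used (\ref{gamma}). Together with (\ref{LR}) we obtain
\begin{equation}\label{leftmult}
  \tau\ast v=\tau\,Sv~,\qquad
  \partial_k\Psi\ast v=(\partial_k\Psi+\hbar\partial_k)v\quad(k\geq2)~.
\end{equation}
These are $r$ regular series whose left multiplications are regular. Their
leading terms are $u_1=f\exp(\partial_1\Psi_0)$ and
$u_k=\partial_k\Psi_0$, $k\geq2$. The matrix $\bpa_lu_k$ is invertible at
$o$ by the remark after (\ref{normalform}).

We now prove (a) by the combinatorial recursion of \cite{Now}.
Associativity says $\delta M_n=R_n$, where
\begin{eqnarray*}
  \delta M_n(u,v,w)&=&uM_n(v,w)-M_n(uv,w)+M_n(u,vw)-M_n(u,v)w~,\\
  R_n(u,v,w)&=&\sum_{0<j<n}\Big(M_j(M_{n-j}(u,v),w)
  -M_j(u,M_{n-j}(v,w))\Big)~.
\end{eqnarray*}
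Inserting (\ref{coeff}) gives
\begin{eqnarray*}
  \delta M_n(u,v,w)&=&\sum\binom{\alpha+\alpha'}{\alpha}
  M_n^{\beta,\,\alpha+\alpha'}\,
  \bpa^\beta u\;\partial^\alpha v\;\partial^{\alpha'}w\\
  &&-\sum\binom{\beta+\beta'}{\beta}M_n^{\beta+\beta',\,\alpha}\,
  \bpa^\beta u\;\bpa^{\beta'}v\;\partial^\alpha w~,
\end{eqnarray*}
with sums over nonzero multiindices. The two sums differentiate $v$ in
different directions and cannot cancel. Hence each $M_n^{\beta\alpha}$
with $|\alpha|+|\beta|\geq3$ is a rational multiple of a coefficient of
$R_n$. Suppose that $M_1,\ldots,M_{n-1}$ are regular. Then so is $R_n$,
and
\begin{displaymath}
  M_n(u,v)~=~p^{lj}\,\bpa_lu\,\partial_jv+\mbox{a regular operator.}
\end{displaymath}
Only the 1-differential part $p^{lj}$ is still in question. The
coefficient of $\hbar^n$ in (\ref{leftmult}), taken for $v=x^j$, shows
that $M_n(u_k,x^j)$ is regular. So $p^{lj}\,\bpa_lu_k$ is regular for all
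$j$ and $k$. Since $\bpa_lu_k$ is invertible, $p^{lj}$ is regular. This
proves (a).

In particular the regular series form an algebra under $\ast$, and $I$ and
$I^{-1}$ are regular. Let $J$ be the set of pointwise products
$(f+\hbar)v$ with $v$ regular. By (\ref{deftau}) and (\ref{leftmult}) it
is the right ideal generated by $\tau$. Exchanging $x$ with $y$, and left
with right, shows that it is also a left ideal. For monomials $a(x)$ and
$b(y)$ we have
\begin{displaymath}
  I\big((x^1+y^1+\hbar)\,ab\big)~=~b\ast(f+\hbar)\ast a~\in~J~.
\end{displaymath}
A differential operator is determined by its values on polynomials, so
$I(J)\subset J$. As $I=1+O(\hbar)$, we get $I(J)=J$. Therefore
$\tilde\tau:=I^{-1}\tau$ lies in $J$. It has the same leading term as
$\tau$, so it is $f+\hbar$ times an invertible regular series.

Applying $I^{-1}$ to $\tau\ast x^k=(x^k+\hbar\delta^k_1)\ast\tau$ gives
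$\tilde\tau\dast x^k=(x^k-\hbar\delta^k_1)\dast\tilde\tau$. The operator
$v\mapsto\tilde\tau\dast Sv$ thus commutes with all $x^k$ and $y^l$, so it
is the multiplication by a function. Evaluating it on $1$ we find
$\tilde\tau\dast v=\tilde\tau\,S^{-1}v$. Now (\ref{crit}) for the dual
product and (\ref{deftau}) yield
\begin{displaymath}
  (S^{-1}-1)\,\bpa_l\tilde\Phi=\hbar\,\bpa_l\log\tilde\tau~,\qquad
  (S^{-1}-1)\,\Phi=-\hbar\,S^{-1}\log\tau~.
\end{displaymath}
With (\ref{defXi}) it follows that
\begin{displaymath}
  (S^{-1}-1)\,\Xi~=~\partial\bpa\big(\log(f+\hbar)-\log f\big)
  +\mbox{regular}~.
\end{displaymath}
This says that $(S^{-1}-1)\Theta$ is regular for
$\Theta=\Xi+\partial\bpa\log(f+\hbar)$. The operator $S^{-1}-1$ is
$\hbar\partial_1$ times an invertible regular operator, so
$\partial_1\Theta$ is regular. By (\ref{Xiformula}) the coefficients of
$\Theta$ are meromorphic, with poles at most along $D$. Since
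$\partial_1f=1$, a pole of $\Theta$ would give a pole of
$\partial_1\Theta$. This proves (b).

We return to the normalized form $\Omega$ and claim that
$\Omega-\partial\bpa G(f)$ is regular. At order zero this is
(\ref{normalform}). Suppose that it holds up to the order $\hbar^n$.
Regular closed $(1,1)$-forms have regular potentials, so up to this order
$\Omega$ agrees with $\partial\bpa(G(f)+\Psi)$ for a regular series $\Psi$
beginning with $\Psi_0$. The form $\Xi_n$ depends only on
$\Omega_0,\ldots,\Omega_n$. Hence (b) shows that
$\Xi_n-\partial\bpa w_n$ is regular, and (\ref{norm}) gives
\begin{displaymath}
  \Omega_{n+1}~=~\zeta(-n)\,\partial\bpa w_n+\mbox{regular}~.
\end{displaymath}
By (\ref{defG}) this is the claim at the order $\hbar^{n+1}$. Thus the
normalized product has a potential $G(f)+\Psi$, and it is regular by (a).
This settles case 3 and completes the proof of Theorem \ref{main}.

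\vspace{3mm}

The argument applies at every point of the complexification. If $g$ is a
polynomial in $z$ and $\bar z$ on $\setC^d$, the quotients (\ref{quot})
are therefore rational functions without poles, and the star product has
polynomial coefficients.

We do not obtain the theorem for all smooth structures. The proof shows
that $P$ is divisible by $\Delta^N$ as a power series, and for smooth
functions this does not always imply divisibility, for example if $\Delta$
is flat at some point. The general $C^\infty$ problem remains open. It is
enough, however, that a single minor is of analytic type:
\begin{theorem}\label{smooth}
  Let $g$ be a smooth K\"ahler--Poisson structure. Suppose that every
  point has a connected holomorphic coordinate neighbourhood on which,
  for some $r$, the rank of $g$ is at most $r$ and some $r\times r$ minor
  of $g$ has the form $\Delta=h\Delta_0$. Here $h$ is smooth and nowhere
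  zero, and $\Delta_0\not\equiv0$ is real analytic with respect to some
  smooth chart. Then $g$ has a star product with separation of variables.
\end{theorem}
This includes every structure for which $\det g$ is, up to a nonvanishing
factor, a power of the defining function of a smooth real hypersurface.
The structures of \cite{LTW,Kar08} are of this kind, and no condition on
the Levi form is needed.

\vspace{3mm}

{\bf Proof:}
On the dense set $\Delta\neq0$ we have the normalized product of the
leaves, with the coefficients (\ref{quot}). If these extend smoothly, the
extensions agree on overlaps and form a star product by continuity. A
theorem of Malgrange \cite[Ch.~VI]{Mal} states that a smooth function is a
smooth multiple of a given real analytic function if and only if this
holds for the Taylor series at every point. The Taylor series of $g$ at a
point satisfies the Jacobi identity, all its minors of size $r+1$ vanish,
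and its minor $\Delta$ is not zero. So it suffices to prove that the
quotients (\ref{quot}) lie in $A$ when $A$ is the ring of formal power
series in $z$ and $\bar z$. This ring is again factorial, and we go
through the preceding proof for a prime $f\in A$ and $\cO=A_{(f)}$.

The facts on nondegenerate structures, including (F) and the independence
of its result from the frame, are identities with rational coefficients
between Taylor coefficients. They hold for formal power series over any
field of characteristic zero. They can then be used in any field $K$ of
characteristic zero with commuting derivations $\partial_\nu$, because the
Taylor homomorphism
\begin{displaymath}
  u~\longmapsto~\sum_\gamma\frac{\partial^\gamma u}{\gamma!}\,\xi^\gamma
\end{displaymath}
embeds $K$ in $K[[\xi]]$ and carries $\partial_\nu$ to
$\partial/\partial\xi^\nu$. The Smith normal form and the cases 1 and 2
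therefore need no change.

In case 3 we replace the choice of the point $o$ by the Taylor
homomorphism with coefficients reduced modulo $f$. It maps $\cO$ to
$\kappa[[\xi]]$, where $\kappa=\cO/f\cO$, and it commutes with the
derivatives. Units go to units. Since $e_1f$ is a unit, $f$ goes to a
series with zero constant term and nonzero linear term. The homomorphism
thus preserves the order of vanishing along $f$, and it is enough to show
that the images of the quotients (\ref{quot}) lie in $\kappa[[\xi]]$. Let
``regular'' now mean ``in $\kappa[[\xi]]$''. The theorem of Frobenius, the
Poincar\'e lemma and the inverse function theorem hold in this ring, so we
obtain the normal form (\ref{normalform}). Subtracting a multiple of $x^1$
from $\Psi_0$ we arrange that $\partial_1\Psi_0$ has no constant term, and
then the exponential on the right of (\ref{deftau}) is defined. The proofs
of (a) and (b) and the final induction are calculations with formal
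series, with $f^{-1}$ and $\log f$ adjoined, and apply as they stand.
Hence the quotients (\ref{quot}) lie in $\cO$ for every prime $f$, and so
in $A$.

\begin{thebibliography}{99}

\bibitem{Boc} S.~Bochner, {\em Curvature in Hermitian metric},
Bull. Amer. Math. Soc. {\bf 53} (1947), 179--195.

\bibitem{BW} M.~Bordemann, S.~Waldmann, {\em A Fedosov star product of
the Wick type for K\"ahler manifolds}, Lett. Math. Phys. {\bf 41} (1997),
243--253.

\bibitem{Dito} G.~Dito, {\em The necessity of wheels in universal
quantization formulas}, arXiv:1308.4386.

\bibitem{Eng} M.~Engli\v{s}, {\em Weighted Bergman kernels and
quantization}, Commun. Math. Phys. {\bf 227} (2002), 211--241.

\bibitem{Gam} N.~L.~Gammelgaard, {\em A universal formula for deformation
quantization on K\"ahler manifolds}, Adv. Math. {\bf 259} (2014),
766--783.

\bibitem{Kar96} A.~V.~Karabegov, {\em Deformation quantizations with
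separation of variables on a K\"ahler manifold}, Commun. Math. Phys.
{\bf 180} (1996), 745--755.

\bibitem{Kar98} A.~V.~Karabegov, {\em On the canonical normalization of a
trace density of deformation quantization}, Lett. Math. Phys. {\bf 45}
(1998), 217--228.

\bibitem{Kar05} A.~V.~Karabegov, {\em Formal symplectic groupoid of a
deformation quantization}, Commun. Math. Phys. {\bf 258} (2005),
223--256.

\bibitem{Kar08} A.~V.~Karabegov, {\em Deformation quantization of a
K\"ahler--Poisson structure vanishing on a Levi nondegenerate
hypersurface}, in: Poisson Geometry in Mathematics and Physics,
Contemp. Math. {\bf 450}, Amer. Math. Soc., 2008.

\bibitem{Kon} M.~Kontsevich, {\em Deformation quantization of Poisson
manifolds}, Lett. Math. Phys. {\bf 66} (2003), 157--216.

\bibitem{LTW} E.~Leichtnam, X.~Tang, A.~Weinstein, {\em Poisson geometry
and deformation quantization near a strictly pseudoconvex boundary},
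J. Eur. Math. Soc. {\bf 9} (2007), 681--704.

\bibitem{Mal} B.~Malgrange, {\em Ideals of Differentiable Functions},
Oxford University Press, 1966.

\bibitem{Now} C.~Nowak, {\em Star products for integrable Poisson
structures on $\mathbb{R}^3$}, Freiburg preprint THEP 97/14 (1997).

\bibitem{Wil} T.~Willwacher, {\em The obstruction to the existence of a
loopless star product}, arXiv:1309.7921.

\end{thebibliography}

\end{document}
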